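# The critical exponent of random walk on dynamical percolation is 3/4 on trees and in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider random walk on critical dynamical percolation with refresh rate $\mu\le1$. We prove that its speed on a regular tree, and its diffusion constant on $\mathbb Z^d$ with $d\ge11$, are of order exactly $\mu^{3/4}$. The previous bounds were $\mu$ from below and $\mu^{1/2}$, up to logarithms, from above. We also find the order throughout the near-critical window $|p-p_c|\le\mu^{1/4}$ and on its subcritical side.

## 1. Introduction

Let $G$ be $\mathbb Z^d$ or the $d$-regular tree $\mathbb T_d$, $d\ge3$, with origin $o$. In dynamical percolation $(\eta_t)$, each edge is refreshed at rate $\mu>0$, and is then open with probability $p\in(0,1)$. We start from the stationary product measure. A walker $X_t$ starts at $o$. At rate 1 it tries a uniformly chosen incident edge, and crosses it if it is open. Define

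$$
\kappa(p,\mu)=\lim_{t\to\infty}\frac{\mathbb E\,\mathrm{dist}(o,X_t)}t\ \text{ on }\mathbb T_d,\qquad
\kappa(p,\mu)=\lim_{t\to\infty}\frac{\mathbb E\|X_t\|_2^2}t\ \text{ on }\mathbb Z^d .
$$

These are the speed and the diffusion constant.

### Previous results

Peres, Stauffer and Steif [PSS] introduced the model and showed that on $\mathbb Z^d$, for fixed $p<p_c$, $\kappa$ has order $\mu$ as $\mu\to0$. Gu, Jiang, Peres, Shi, Wu and Yang [G1, G2] proved the same on trees. They also proved that for fixed $p>p_c$ the order is 1 on both graphs. At $p_c$, the best bounds I know of are

$$
c\mu\le\kappa(p_c,\mu)\le C\sqrt{\mu\log(1/\mu)}\quad\text{on }\mathbb T_d\ \text{[G1]},
$$

$$
c\mu\le\kappa(p_c,\mu)\le C\sqrt\mu\,\log(1/\mu)\quad\text{on }\mathbb Z^d,\ d\ge11\ \text{[PSoS, G2]}.
$$

These leave the critical exponent anywhere in $[1/2,1]$.

### New results

**Theorem 1.** Let $G=\mathbb T_d$ with $d\ge3$, or $G=\mathbb Z^d$ with $d\ge11$. There are $c,C,\varepsilon_0>0$, depending only on $G$, such that for all $0<\mu\le1$,

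$$
c\,\mu^{3/4}\le\kappa(p_c,\mu)\le C\mu^{3/4}.
$$

More generally, if $|p-p_c|\le\varepsilon_0$, then

$$
\frac{c\,\mu}{|p-p_c|+\mu^{1/4}}\le\kappa(p,\mu)\le C\left(\frac{\mu}{|p-p_c|+\mu^{1/4}}+(p-p_c)_+^3\right).\tag{1}
$$

The two sides have the same order when $p\le p_c+\mu^{1/4}$. On $\mathbb T_d$ the upper bound is sharp, up to a constant, for all $|p-p_c|\le\varepsilon_0$.

**Theorem 2.** On every $\mathbb Z^d$ and every $\mathbb T_d$, the ratio $\kappa(p,\mu)/p$ is nondecreasing in $p$. Moreover, $\kappa(p,\mu)$ is nondecreasing and concave in $\mu$.

The exponent has a simple explanation, in the spirit of physicists' scaling arguments for "stirred" percolation. The walker is in a cluster of intrinsic radius $r$ for a fraction $1/r$ of the time. It needs time $r^3$ to cross that cluster, while a path of length $r$ stays open for time $1/(\mu r)$. These times agree at $r=\mu^{-1/4}$, which suggests $\kappa\approx r^{-1}\cdot r/r^3=\mu^{3/4}$.

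### Method

Part of our argument resembles the scheme that Hryniv and Menshikov [HM] used for the velocity of a growing microtubule. Their process carries its memory in a "head" whose marks expire independently. The head is dominated by a birth-and-death chain, and the process regenerates whenever the head is empty. They then compare the process monotonically with a simpler one in which extra conversions of marks are enforced.

Here the head consists of the edges whose state the walker still knows. Such regeneration times were already used for this model in [PSS, HS, G1], but their mean is far too large to give Theorem 1 directly. We use them instead to construct an exact corrector. This yields a Dirichlet principle of the type in [KV, DFGW], which also covers the speed on the tree. The principle shows that enforced closure of edges lowers $\kappa$. For the lower bound we can therefore close edges until the clusters have just the scale $r$ above. The main work is in Sections 4 and 5, which prove matching bounds for the variational problem.

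## 2. Setting and percolation inputs

The implicit constants in $\lesssim$ and $\asymp$ depend only on $G$.

View $G$ as the Cayley graph of a group $\Gamma$, with edges $\{x,xs\}$ for $s\in S$ and degree $\Delta=|S|$. For the tree, $\Gamma$ is the free product of $d$ copies of $\mathbb Z/2$. The group acts on vertices, edges and configurations by left translation. Write $|x|=\mathrm{dist}(o,x)$.

We use a Hilbert space $H$, an orthogonal representation $\pi$, and a map $b:\Gamma\to H$.

* On $\mathbb Z^d$, take $H=\mathbb R^d$, $\pi$ trivial and $b(x)=x$.
* On $\mathbb T_d$, take the classical embedding. Here $H$ consists of the square-summable antisymmetric functions on oriented edges, with each edge counted once in the norm. The representation $\pi$ is translation, and $b(x)$ is the unit flow along the geodesic from $o$ to $x$. Thus $\|b(x)\|^2=|x|$.

In both cases $x\cdot\xi=b(x)+\pi(x)\xi$ is an action of $\Gamma$ on $H$ by affine isometries, $x\cdot b(y)=b(xy)$, and

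$$\kappa=\lim_{t\to\infty} t^{-1}\,\mathbb E\|b(X_t)\|^2 .$$

For static percolation, let $K_x$ be the cluster of $x$, viewed as a subgraph with $|K_x|$ vertices. Put

$$\tau(x,y)=\mathbb P_p(x\leftrightarrow y),\qquad\chi=\mathbb E_p|K_o|,\qquad R=1+\max_{y\in K_o}\|b(y)\|.$$

Write $\tau^k$ for matrix powers, and $\tau_c$ for $\tau$ at $p_c$. We use the Harris and BK inequalities, and the tree-graph inequality [AN]

$$\mathbb P(y,z\in K_x)\le\sum_w\tau(x,w)\tau(w,y)\tau(w,z).\tag{2}$$

We also use the mass-transport principle [LP, Chapter 8]. In particular, if $p<p_c$ and $w(x,\eta)$ is integrable and invariant under simultaneous translation of both arguments, then

$$\mathbb E\,w(o)=\mathbb E\Big[|K_o|^{-1}\sum_{x\in K_o}w(x)\Big].\tag{3}$$

**Lemma 3.** For the graphs of Theorem 1 and $p\in[p_c/2,p_c)$:

* **(P1)** $\chi\asymp(p_c-p)^{-1}$.
* **(P2)** $\mathbb E_p[|K_o|\wedge m]\lesssim\sqrt m$ for all $m>0$.
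* **(P3)** $\mathbb E_pR^4\lesssim(p_c-p)^{-1}$.
* **(P4)** $\sup_x\tau_c^5(o,x)<\infty$, and $\tau_c^4(o,x)\to0$ as $|x|\to\infty$.
* **(P5)** $\sum_y\tau_c(o,y)\mathbf 1\{\|y\cdot\xi-\xi\|\le\ell\}\lesssim\ell^2$ for all $\xi\in H$ and $\ell\ge1$.

*Proof.* On $\mathbb Z^d$, $d\ge11$, [FH, Corollary 1.3 and Theorem 1.4] give (P1) and

$$\mathbb P_{p_c}(|K_o|\ge n)\lesssim n^{-1/2},\qquad\tau_c(o,x)\asymp(1+|x|)^{2-d}.$$

These imply (P2) and (P5). Convolution gives $\tau_c^k(o,x)\lesssim(1+|x|)^{2k-d}$ for $2k<d$, hence (P4). By [HMS, Theorem 1.2],

$$\mathbb P_p(o\leftrightarrow\partial[-r,r]^d)\lesssim r^{-2}e^{-cr\sqrt{p_c-p}}.$$

Multiplying by $r^3$ and summing gives (P3).

On the tree, (P1) and (P2) are classical facts about branching processes. A first-moment bound at depth $k$, followed by Kolmogorov's survival estimate, shows that $K_o$ reaches depth $2k$ with probability $\lesssim(p/p_c)^k/k$. This gives (P3). The kernel $\tau_c(o,x)=(d-1)^{-|x|}$ is a multiple of the Green function of simple random walk. It is therefore bounded on $\ell^2$, which gives (P4).

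For (P5) on the tree, let $|y|=k\ge3$ and $j=\lfloor k/3\rfloor$. Let $B(y)$ be the edge set of the subtree descending from the depth-$j$ ancestor of $y$. There are at least $2^j$ such subtrees, and they are disjoint. By Markov's inequality, for all but a fraction $O(2^{-j})$ of the sphere,

$$\|\xi\mathbf 1_{B(y)}\|\le\|\xi\|/100\quad\text{and}\quad\|\xi\mathbf 1_{B(y^{-1})}\|\le\|\xi\|/100 .$$

The set $B(y)\cap yB(y^{-1})$ contains at least $k/3$ edges of the geodesic from $o$ to $y$. Also $B(y)^c\subset yB(y^{-1})$. Restricting $y\cdot\xi-\xi=b(y)+\pi(y)\xi-\xi$ first to $B(y)\cap yB(y^{-1})$ and then to $B(y)^c$ gives, for such $y$,

$$\|y\cdot\xi-\xi\|\ge\max\Big\{\sqrt{k/3}-\tfrac1{50}\|\xi\|,\ \tfrac{49}{50}\|\xi\|-\sqrt k\Big\}\ge\tfrac12\sqrt k .$$

Each sphere has $\tau_c$-mass at most $3/2$. So radii $k\le4\ell^2$ contribute $O(\ell^2)$, and larger radii contribute $O(1)$. ∎

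## 3. Regeneration and the Dirichlet principle

This section applies to every $\mathbb Z^d$ and $\mathbb T_d$.

A *field* is a map $f(x,\eta)\in H$ such that $f(\gamma x,\gamma\eta)=\gamma\cdot f(x,\eta)$ for all $\gamma\in\Gamma$, and whose *profile* $g=f(o,\cdot)$ lies in $L^2(\mathbb P_p;H)$. Equivalently, $f(x,\eta)=b(x)+\pi(x)g(x^{-1}\eta)$.

Let $\nabla_eg$ be the value of $g$ with $e$ open minus its value with $e$ closed. Define

$$A(f)=\frac1\Delta\sum_{s\in S}\mathbb E\big[\eta_{\{o,s\}}\|f(s,\eta)-f(o,\eta)\|^2\big],$$

$$D(f)=D(g)=p(1-p)\sum_e\mathbb E\|\nabla_eg\|^2=\sum_I|I|\,\|\hat g(I)\|^2 .$$

Here $I$ ranges over finite edge sets, $\hat g(I)=\mathbb E[g\prod_{e\in I}\tilde\eta_e]$, and $\tilde\eta_e=(\eta_e-p)/\sqrt{p(1-p)}$. Note that $\sqrt D$ is a seminorm in $g$.

**Proposition 4.** With $Q=A+2\mu D$, we have $\kappa(p,\mu)=\min_fQ(f)$, the minimum being over all fields.

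*Proof.* **The generator.** Put $\bar\eta_t=X_t^{-1}\eta_t$. The process $(X_t,\eta_t)$ is reversible for counting measure times $\mathbb P_p$. By translation invariance,

$$(\eta_0,X_t,\bar\eta_t)\overset{\rm law}=(\bar\eta_t,X_t^{-1},\eta_0).\tag{4}$$

Hence $T_tg(\eta)=\mathbb E_\eta[\pi(X_t)g(\bar\eta_t)]$ is a self-adjoint contraction semigroup on $L^2(\mathbb P_p;H)$. Its generator $L$ is the sum of the Fourier multiplier $-\mu|I|$ and the bounded operator

$$g\mapsto\Delta^{-1}\sum_s\eta_{\{o,s\}}\big(\pi(s)g(s^{-1}\eta)-g(\eta)\big).$$

Functions of finitely many edges therefore form a core.

Let $V(\eta)=\Delta^{-1}\sum_s\eta_{\{o,s\}}b(s)$. Expanding the square in $A$ and using $\pi(s^{-1})b(s)=-b(s^{-1})$ gives

$$Q(f)=A(b)-4\langle V,g\rangle+2\|(-L)^{1/2}g\|^2.\tag{5}$$

For $g$ in the core, Dynkin's martingale

$$M_t=f(X_t,\eta_t)-f(o,\eta_0)-\int_0^t\pi(X_u)(V+Lg)(\bar\eta_u)\,du$$

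satisfies $\mathbb E\|M_t\|^2=tQ(f)$, because $\bar\eta$ is stationary and each edge flips at mean rate $2p(1-p)\mu$. By approximation, this identity holds for all $g$ in the domain of $L$.

Suppose that $-Lg_*=V$ has a solution, and let $f_*$ be its field. By (5), $f_*$ minimizes $Q$. For $f_*$, the difference $M_t-b(X_t)$ is bounded in $L^2$, so $\kappa=Q(f_*)$. By the spectral theorem, $g_*$ exists provided that

$$\sup_t\Big\|\int_0^tT_uV\,du\Big\|_{L^2}<\infty.\tag{6}$$

**A harmonic base point.** Choose $\xi_*\in H$ with $\Delta^{-1}\sum_ss\cdot\xi_*=\xi_*$. On $\mathbb Z^d$ take $\xi_*=0$. On the tree, $\pi$ is contained in a multiple of the regular representation. Kesten's theorem gives $\|\Delta^{-1}\sum_s\pi(s)\|<1$, so the equation has a solution. Then $x\mapsto x\cdot\xi_*$ is harmonic on the tree, and its spherical averages equal $\xi_*$.

On either graph, it follows that $\mathbb E[Y^{-1}\cdot\xi_*]=\xi_*$ for every integrable random vertex $Y$ whose law is invariant under the automorphisms fixing $o$.

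Dynkin's formula gives $\mathbb E[X_t\cdot\xi_*\mid\eta_0]=T_t\xi_*+\int_0^tT_uV\,du$. By (4), to prove (6) it suffices to bound $\mathbb E[X_t^{-1}\cdot\xi_*\mid\bar\eta_t]$ in $L^2$, uniformly in $t$.

**Regeneration.** The *head* is the set of edges that have been tried and have not been refreshed since they were last tried. Given the history of the attempts, their outcomes and the head, the edges outside the head are independent Bernoulli($p$). So the process seen from the walker starts afresh whenever the head is empty.

Call a maximal time interval with nonempty head a *cycle*. The head gains at most one edge per attempt and loses each edge at rate $\mu$. Its size is thus dominated by a birth-and-death chain with a birth at each attempt and death rate $\mu$ per individual. Started from 1, this chain reaches 0 after a time and a number of jumps that both have exponential moments [HM, Proposition A.1]. Hence the duration $\zeta_1$ and number of attempts $\nu_1$ of a cycle have all moments.

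Fix $t$. Let $\sigma$ be the starting time of the cycle in progress at $t$, with $\sigma=t$ if the head is empty. Write $X_t=X_{\sigma-}W$, and let $\nu\ge|W|$ be the number of attempts in $[\sigma,t]$. Cycles start at rate at most 1, so

$$\mathbb E\nu^2\le\int_0^t\mathbb E[\nu_1^2;\zeta_1>t-u]\,du\le\mathbb E[\nu_1^2\zeta_1]<\infty .$$

Given $\sigma$, regeneration makes $X_{\sigma-}$ independent of $(W,\bar\eta_t)$. Its conditional law is invariant under the automorphisms fixing $o$. Since the action is affine,

$$\mathbb E[X_t^{-1}\cdot\xi_*\mid\sigma,W,\bar\eta_t]=W^{-1}\cdot\xi_* .$$

The right side has norm at most $\nu+\|\xi_*\|$. This proves (6). ∎

**Lemma 5.** Let $(\eta_e,\omega_e)$ be i.i.d. pairs, with $\eta_e$ Bernoulli($p$) and $\omega_e$ finite-valued. Put $\rho^2=\operatorname{Var}(\mathbb E[\tilde\eta_e\mid\omega_e])$, and assume $0<\rho<1$. Let $g=\mathbb E[\varphi(\omega)\mid\eta]$ with $\varphi\in L^2$. Then:

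* (a) $D(g)\le(1-\rho^2)^{-1}\mathbb E\|\varphi\|^2$.
* (b) If $\omega_e$ is Bernoulli, then $D(g)\le\rho^2D(\varphi)$, where $D(\varphi)$ is computed for the law of $\omega$.

*Proof.* Write $\mathbb E[\tilde\eta_e\mid\omega_e]=\rho k_e$. The products $k_I=\prod_{e\in I}k_e$ are orthonormal, and $\hat g(I)=\rho^{|I|}\mathbb E[\varphi k_I]$. Bessel's inequality and $j\rho^{2j}\le(1-\rho^2)^{-1}$ give (a). In case (b), the $k_I$ are the Fourier basis for $\omega$ up to sign, which gives (b). ∎

**Proof of Theorem 2.** By Proposition 4, $\kappa$ is a minimum of nondecreasing affine functions of $\mu$. This gives the claims about $\mu$.

Let $p'<p$. Obtain $\eta'$ from $\eta$ by closing each open edge independently with probability $1-p'/p$. If $f$ is a field at density $p$, then $f'(x,\eta')=\mathbb E[f(x,\eta)\mid\eta']$ is a field at density $p'$. Jensen's inequality gives $A(f')\le(p'/p)A(f)$. The squared correlation of $\eta_e$ and $\eta'_e$ is

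$$\frac{p'(1-p)}{p(1-p')}\le\frac{p'}p,$$

so Lemma 5(b) gives $D(f')\le(p'/p)D(f)$. Hence $\kappa(p',\mu)\le(p'/p)\kappa(p,\mu)$. ∎

## 4. The upper bound

From now on $G$ is as in Theorem 1.

**Proposition 6.** For $0<\varepsilon\le\min(p_c/2,1/8)$ and $\mu>0$,

$$\kappa(p_c-\varepsilon,\mu)\lesssim\mu/\varepsilon,\qquad\kappa(p_c+\varepsilon,\mu)\lesssim\varepsilon^3+\mu/\varepsilon .$$

Take the standard monotone coupling $\eta^-\le\eta\le\eta^+$ with densities $p_c-\varepsilon$, $p=p_c+\varepsilon$ and $p_c+3\varepsilon$. Call the clusters of $\eta^-$ *blocks*, and call the edges of $\eta^+\setminus\eta^-$ *marked*. Given $\eta^-$, its closed edges are marked independently with a probability $\alpha\le8\varepsilon$. Give the vertices independent exponential labels $U_x$ of mean 1.

Let $(n,R)$ and $(n',R')$ be independent copies of $(|K_o|,R)$ at density $p_c-\varepsilon$. By (2), $\mathbb En^2\le\chi^3$. So (P1)–(P3) and Cauchy–Schwarz give

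$$\mathbb En\lesssim\varepsilon^{-1},\qquad\mathbb E[nR^2]\lesssim\varepsilon^{-2},\qquad\mathbb E[(n\wedge n')R^2]\lesssim\mathbb E[\sqrt n\,R^2]\lesssim\varepsilon^{-1}.\tag{7}$$

### 4.1 Chains of blocks

A *$k$-chain from $v_0$* is a sequence of oriented edges $(u_0,v_1),\dots,(u_{k-1},v_k)$ such that $u_i$ lies in the block $B_i$ of $v_i$, and $B_0,\dots,B_k$ are distinct. Put

$$n_i=|B_i|,\qquad R_i=1+\max_{y\in B_i}\|b(y)-b(v_i)\| .$$

For $y\in B_0$ and $y'\in B_k$, the triangle inequality gives

$$\|b(y)-b(y')\|^2\le4(k+1)\sum_{j=0}^kR_j^2 .\tag{8}$$

**Lemma 7.** If $\Psi\ge0$ is nondecreasing in each of $n_0,R_0,\dots,n_k,R_k$, then

$$\mathbb E\sum_{k\text{-chains from }o}\frac{\Psi}{n_0\cdots n_{k-1}}\le\Delta^k\,\mathbb E^{\rm ind}\Psi ,$$

where under $\mathbb E^{\rm ind}$ the pairs $(n_i,R_i)$ are independent copies of $(n,R)$.

The same bound holds for a sum over pairs consisting of a $k$-chain and an $l$-chain from two given vertices, with all blocks distinct. In that case one divides by the sizes of all nonfinal blocks, and the factor is $\Delta^{k+l}$.

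*Proof.* Reveal the blocks in order. Choose $u_i$ uniformly in $B_i$, and $v_{i+1}$ uniformly among its neighbours. Abort if $v_{i+1}$ lies in a revealed block. Given $\eta^-$, each chain is produced with probability $\Delta^{-k}/(n_0\cdots n_{k-1})$.

Given the past, each new block is a percolation cluster in $G$ with the earlier blocks deleted. It can therefore be coupled inside a translate of an independent copy of $K_o$. This proves the first claim. For two chains, explore one after the other. ∎

### 4.2 The subcritical bound

Let $Y(x)$ be the vertex of smallest label in the block of $x$, and let $f_0(x,\eta^-)=\mathbb E[b(Y(x))\mid\eta^-]$. This field is constant on blocks, so $A(f_0)=0$.

Opening a closed edge changes $Y(o)$ only if that edge is a 1-chain from $o$ and the smallest label of $B_0\cup B_1$ lies in $B_1$. The latter has conditional probability $n_1/(n_0+n_1)\le(n_0\wedge n_1)/n_0$. Jensen's inequality, (8), Lemma 7 and (7) give

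$$D(f_0)\lesssim\mathbb E[(n\wedge n')(R^2+R'^2)]\lesssim\varepsilon^{-1}.\tag{9}$$

By Proposition 4, this proves the first bound of Proposition 6.

### 4.3 A field above $p_c$

Call $x$ a *seed* if $U_x\le h:=M\varepsilon^2$. The seeds are a ghost field in the sense of [AB]. By (P2), we can fix $M=M(G)$ so large that

$$\alpha\Delta\,\mathbb E[n\wedge h^{-1}]\le\tfrac12 .\tag{10}$$

We will use this together with

$$e^{-hm}\le e^{-hm/2}\le(m\wedge h^{-1})/m\qquad(m>0).\tag{11}$$

Let $\delta(x,y)$ be the least number of marked edges on an $\eta^+$-open path from $x$ to $y$. Define the *centre* $Z(x)$ as follows.

* If the $\eta^+$-cluster of $x$ contains a seed, $Z(x)$ is the seed $y$ that minimizes $(\delta(x,y),U_y)$ lexicographically. It exists because blocks are finite.
* Otherwise the cluster is almost surely finite, and $Z(x)$ is its vertex of smallest label.

The map $Z$ is constant on blocks. A $\delta$-optimal path from $x$ to $Z(x)$ never returns to a block it has left, so it determines a chain of marked edges. The definition of $Z$ gives three properties of this chain:

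1. $Z(x)$ has the smallest label in the final block.
2. Every label in the earlier blocks exceeds $\max(h,U_{Z(x)})$.
3. Every vertex in the blocks of the chain has centre $Z(x)$.

For the third property, note that a better seed for a vertex on the path would also be a better seed for $x$.

**Lemma 8.** For every $s\in S$:

* (a) $\mathbb E\|b(Z(o))-b(Y(o))\|^2\lesssim1$.
* (b) $\mathbb E\big[\|b(Z(o))-b(Z(s))\|^2;\ \{o,s\}\text{ is marked}\big]\lesssim\varepsilon^2$.

*Proof.* (a) If $Z(o)\ne Y(o)$, the chain from $o$ to its centre has length $k\ge1$. Condition on $\eta^-$, fix a $k$-chain, and put $m=n_0+\dots+n_{k-1}$. Its edges are all marked with probability $\alpha^k$.

Independently of the marks, the first $k$ blocks are seedless with probability $e^{-hm}$. Given this, their smallest label has mean $h+1/m$. So the probability that all their labels exceed both $h$ and the smallest label of $B_k$ is at most

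$$e^{-hm}\min\{1,n_k(h+1/m)\}\le2e^{-hm/2}\min\{1,n_k/m\}.$$

Consider the term $R_j^2$ in (8). Put $i_0=j$ if $j<k$, and $i_0=0$ if $j=k$. By (11), the last display is at most

$$\frac{2\,(n_{i_0}\wedge n_k)}{n_0\cdots n_{k-1}}\prod_{i<k,\ i\ne i_0}(n_i\wedge h^{-1}).$$

Sum over chains using Lemma 7 and (10). Since $j\in\{i_0,k\}$, the expectation in (a) is at most

$$8\sum_{k\ge1}(k+1)^2\,2^{-(k-1)}\,\alpha\Delta\,\mathbb E[(n\wedge n')R^2]\lesssim1 .$$

(b) Suppose that $\{o,s\}$ is marked and $Z(o)\ne Z(s)$. The two vertices lie in one $\eta^+$-cluster, so both centres are seeds. By property 3, their chains have no block in common.

Let the chains have lengths $k,l\ge0$. Given $\eta^-$, their edges and $\{o,s\}$ are all marked with probability $\alpha^{k+l+1}$. A nonfinal block of size $m$ must be seedless, which has probability $e^{-hm}$. A final block of size $m$ must contain a seed, which has probability at most $hm$. The squared distance is at most $k+l+2$ times the sum of $R_j^2$ over all the blocks.

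Apply Lemma 7 to each term $R_j^2$. Use (11) on the nonfinal blocks not carrying $R_j^2$, and $e^{-hm}\le1$ on a nonfinal block carrying it. By (7) and (10), the blocks contribute the following factors.

| Block | Not carrying $R_j^2$ | Carrying $R_j^2$ |
|---|---|---|
| Nonfinal | at most $1/2$ | $\alpha\Delta\,\mathbb E[nR^2]\lesssim\varepsilon^{-1}$ |
| Final | $h\,\mathbb En\lesssim\varepsilon$ | $h\,\mathbb E[nR^2]\lesssim1$ |

There are two final blocks, so in either case the product is $\lesssim2^{-k-l}\varepsilon$. The edge $\{o,s\}$ contributes a further factor $\alpha$. The total is

$$\lesssim\alpha\varepsilon\sum_{k,l\ge0}(k+l+2)^22^{-k-l}\lesssim\varepsilon^2.\qquad∎$$

**End of the proof of Proposition 6.** Let $f(x,\eta)=\mathbb E[b(Z(x))\mid\eta]$. By Lemma 8(a) and (P3), this is a field.

If $e=\{o,s\}$ is open in $\eta$, then $Z(o)=Z(s)$ unless $e$ is marked. Given $\eta$, such an edge is marked with probability $2\varepsilon/p$. Conditional Cauchy–Schwarz gives

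$$\eta_e\|f(s,\eta)-f(o,\eta)\|^2\le\frac{2\varepsilon}p\,\mathbb E\big[\|b(Z(o))-b(Z(s))\|^2\mathbf 1_{\{e\text{ marked}\}}\,\big|\,\eta\big].$$

By Lemma 8(b), $A(f)\lesssim\varepsilon^3$.

To bound $D(f)$, put $\omega=(\eta^-,\eta^+)$ and $\varphi(\omega)=\mathbb E[b(Z(o))-b(Y(o))\mid\omega]$. Then

$$f(o,\eta)=\mathbb E[f_0(o,\eta^-)\mid\eta]+\mathbb E[\varphi(\omega)\mid\eta].$$

The first term has $D\lesssim\varepsilon^{-1}$ by Lemma 5(b) and (9).

For the second term, $\omega_e$ determines $\eta_e$ unless $e$ is marked. An edge is marked with probability $4\varepsilon$, and then $\eta_e$ is a fair coin. Hence $1-\rho^2=\varepsilon/(p(1-p))\ge4\varepsilon$. Lemmas 5(a) and 8(a) show that this term also has $D\lesssim\varepsilon^{-1}$.

Thus $Q(f)\lesssim\varepsilon^3+\mu/\varepsilon$, and Proposition 4 completes the proof. ∎

## 5. The lower bound

**Proposition 9.** There is $\chi_0=\chi_0(G)$ such that, if $p\in[p_c/2,p_c)$ and $\chi\ge\chi_0$, every field satisfies

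$$\chi\lesssim D(f)+\chi^4A(f).$$

Consequently $\kappa(p,\mu)\gtrsim\min\{\mu\chi,\chi^{-3}\}$.

We show that a field takes values about $\sqrt\chi$ apart on two large clusters that come close to each other. Opening a bounded number of edges joins the two clusters, so this difference must be paid for in $A$ or in $D$.

*Proof.* Fix $f$ with $D=D(f)<\infty$, and write $A=A(f)$.

Call a cluster *big* if it has at least $N=a\chi^2$ vertices. By (P2), we can fix $a=a(G)>0$ so that $\mathbb E[|K_o|;|K_o|<N]\le\chi/2$. Let $\beta=\mathbb P(K_o\text{ is big})$. Cauchy–Schwarz with $\mathbb E|K_o|^2\le\chi^3$, and Markov's inequality, give

$$\frac1{4\chi}\le\beta\le\frac1{a\chi}.\tag{12}$$

Using $\mathbf 1\{K_x\text{ big}\}\le|K_x|/N$ and (2),

$$\mathbb P(y\in K_x,\ K_x\text{ big})\le\frac\chi N\,\tau^2(x,y).\tag{13}$$

If $K'_y$ is the cluster of $y$ in an independent configuration, summing over a common vertex gives

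$$\mathbb P(K_x\text{ and }K'_y\text{ are big and intersect})\le\Big(\frac\chi N\Big)^2\tau^4(x,y).\tag{14}$$

Both events are increasing, so both bounds also hold for percolation on subgraphs of $G$.

For a finite connected subgraph $K$, define

$$\bar f(K,\eta)=\frac1{|K|}\sum_{u\in K}f(u,\eta),\qquad F(K)=\mathbb E[\bar f(K,\eta)\mid K\text{ is a cluster}].$$

Then $F(\gamma K)=\gamma\cdot F(K)$.

**Step 1: $F(K_o)$ is not concentrated.** Fix $\xi\in H$ and $\ell\ge1$. Let

$$w(x)=\mathbf 1\{K_x\text{ big},\ \|F(K_x)-x\cdot\xi\|\le\ell\},$$

and let $q(x)$ be the average of $w$ over $K_x$. If $x\in K_o$ and $w(o)=w(x)=1$, then $\|x\cdot\xi-\xi\|\le2\ell$. Applying (3) to $wq$, and then (P5), gives

$$\mathbb E\,q(o)^2=\mathbb E[w(o)q(o)]\lesssim\ell^2/N .$$

Applying (3) to $w$, and then Cauchy–Schwarz, gives

$$\mathbb E\,w(o)=\mathbb E\,q(o)\lesssim(\beta\ell^2/N)^{1/2}.$$

Take $\ell=c_1\sqrt\chi$ with $c_1=c_1(G)$ small, and take $\chi_0$ so large that $\ell\ge1$. By (12),

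$$\mathbb P(K_o\text{ big},\ \|F(K_o)-\xi\|\le\ell)\le\beta/2\qquad\text{for every }\xi\in H.\tag{15}$$

**Step 2: two nearby clusters.** By (P4), we can fix $z=z(G)\ne o$ with $\tau_c^4(o,z)\le a^2/64$. Then the bound (14) for the pair $(o,z)$ is at most $\beta^2/4$.

Combine this with (15). With probability at least $\beta^2/4$, the independent clusters $K_o$ and $K'_z$ are big, vertex-disjoint, and satisfy $\|F(K_o)-F(K'_z)\|>\ell$.

For vertex-disjoint $K\ni o$ and $K'\ni z$,

$$\mathbb P(K_o=K,\ K_z=K')\ge\mathbb P(K_o=K)\,\mathbb P(K_z=K'),$$

because every edge constrained by both events is required by both to be closed. Let $\mathcal B$ be the event that $K_o$ and $K_z$ are big and distinct. We conclude that

$$\mathbb E\big[\|F(K_o)-F(K_z)\|;\mathcal B\big]\ge\ell\beta^2/4\gtrsim\chi^{-3/2}.\tag{16}$$

**Step 3: replacing $F$ by $\bar f$.** If $K$ and $K'$ are big and vertex-disjoint and $F(K)\ne F(K')$, let $\Phi(K,K')$ be the unit vector in the direction of $F(K)-F(K')$. Otherwise let $\Phi(K,K')=0$. The left side of (16) equals

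$$\mathbb E\langle\Phi(K_o,K_z),F(K_o)-F(K_z)\rangle.$$

Put $r(K)=\bar f(K,\eta)-F(K)$. We claim that

$$\big|\mathbb E\langle\Phi(K_o,K_z),r(K_o)\rangle\big|\lesssim\chi^{-2}\sqrt D .\tag{17}$$

Let $\Sigma=\sum_{x\in K_o}\Phi(K_o,K_{xz})$. By (3), the expectation in (17) equals $\mathbb E[|K_o|^{-1}\langle\Sigma,r(K_o)\rangle]$. Now $\mathbb E[r(K_o)\mid K_o]=0$, and $\Sigma=0$ unless $K_o$ is big. So the left side of (17) is at most

$$N^{-1}\big(\mathbb E\|r(K_o)\|^2\big)^{1/2}\big(\mathbb E\operatorname{Var}(\Sigma\mid K_o)\big)^{1/2}.\tag{18}$$

Variances and covariances of vectors are taken with the inner product of $H$.

Given $K_o$, the edges not touching $K_o$ are independent and the others are determined. Jensen's inequality, (3), and the Efron–Stein inequality for the undetermined edges give

$$\mathbb E\|r(K_o)\|^2\le\mathbb E\operatorname{Var}(f(o,\eta)\mid K_o)\le D .$$

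Next condition on $K_o=K$, and write $\phi=\Phi(K,\cdot)$. Terms of $\Sigma$ with $xz\in K$ vanish. For $y,y'\notin K$, the clusters $K_y$ and $K_{y'}$ are those of percolation on $G\setminus K$.

Let $K'$ be the cluster of $y'$ in an independent percolation on $G\setminus K$. Let $K''$ be the component of $y'$ in $K'$ after deleting the vertices of $K_y$. If $y'\in K_y$, set $K''=\varnothing$ and $\phi(K'')=0$. Given $K_y\not\ni y'$, the cluster $K_{y'}$ has the law of $K''$. Therefore

$$\operatorname{Cov}(\phi(K_y),\phi(K_{y'}))=\mathbb E[\|\phi(K_y)\|^2;\,y'\in K_y]+\mathbb E\langle\phi(K_y),\phi(K'')-\phi(K')\rangle .$$

The last inner product vanishes unless $K_y$ and $K'$ are big and intersect. By (13) and (14), the covariance is at most

$$\frac\chi N\tau^2(y,y')+2\Big(\frac\chi N\Big)^2\tau^4(y,y').$$

Harris's inequality gives $\tau^k(xz,x'z)\le p^{-2|z|}\tau^k(x,x')$. Sum over $x,x'\in K_o$ and use (2):

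$$\mathbb E\operatorname{Var}(\Sigma\mid K_o)\lesssim\chi\big(\chi^{-1}\tau^4(o,o)+\chi^{-2}\tau^6(o,o)\big)\lesssim1 .$$

The last step uses (P4), with $\tau^4\le\tau^5$ and $\tau^6(o,o)\le\chi\sup_x\tau^5(o,x)$. Inserting these bounds in (18) proves (17).

The same bound holds with $r(K_z)$ in place of $r(K_o)$: translate by $z^{-1}$, use the antisymmetry of $\Phi$, and repeat the argument with $z^{-1}$. Hence (16) yields

$$\chi^{-3/2}\lesssim\chi^{-2}\sqrt D+\mathbb E\big[\|\bar f(K_o,\eta)-\bar f(K_z,\eta)\|;\mathcal B\big].\tag{19}$$

**Step 4: joining the clusters.** Fix a geodesic $P$ of $G$ from $o$ to $z$. Let $\eta^P$ be $\eta$ with the edges of $P$ opened. The symbols $K_o,K_z$ still refer to clusters of $\eta$.

Open these edges one at a time. The law of each resulting configuration has density at most $p^{-|z|}\lesssim1$ with respect to $\mathbb P_p$. Also, for any fixed edge $e$, equivariance gives

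$$\sum_u\mathbb E\|\nabla_ef(u,\cdot)\|^2=\sum_u\mathbb E\|\nabla_{u^{-1}e}f(o,\cdot)\|^2\lesssim D,$$

since an edge has at most two stabilizing group elements. It follows that

$$\sum_u\mathbb E\|f(u,\eta^P)-f(u,\eta)\|^2\lesssim D.$$

Conditioning on $K_o$ shows that $\mathbb P(\mathcal B)\le\beta^2$. So for $x\in\{o,z\}$, Cauchy–Schwarz gives

$$\mathbb E\big[\|\bar f(K_x,\eta^P)-\bar f(K_x,\eta)\|;\mathcal B\big]\lesssim\beta\sqrt{D/N}\lesssim\chi^{-2}\sqrt D .\tag{20}$$

It remains to bound

$$\Lambda=\mathbb E\big[\|\bar f(K_o,\eta^P)-\bar f(K_z,\eta^P)\|;\mathcal B\big].$$

Let $E_P(u,v)$ be the event that $u\leftrightarrow v$ and every open path from $u$ to $v$ uses an edge of $P$. On $\mathcal B$, we have $\eta^P\in E_P(u,v)$ for all $u\in K_o$ and $v\in K_z$. The density bound gives

$$\Lambda\lesssim N^{-2}\sum_{u,v}\mathbb E\big[\|f(u,\eta)-f(v,\eta)\|;E_P(u,v)\big].$$

Translate each term by $u^{-1}$, and let $d_\eta$ denote distance in the open subgraph. A fixed shortest open path from $o$ to $v$ shares an edge with $u^{-1}P$ for at most $2|z|\,d_\eta(o,v)$ values of $u$. Thus

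$$\Lambda\lesssim N^{-2}\,\mathbb E\sum_{v\in K_o}d_\eta(o,v)\,\|f(o,\eta)-f(v,\eta)\| .$$

Let $\psi(x)$ be the maximum of $\|f(y,\eta)-f(x,\eta)\|$ over open edges $\{x,y\}$, or 0 if there are none. Then $\mathbb E\psi(o)^2\le\Delta A$. Bound $\|f(o,\eta)-f(v,\eta)\|$ by the sum of $\psi(x)$ over the vertices $x$ lying on shortest open paths from $o$ to $v$. Translating $x$ to $o$ gives

$$\Lambda\lesssim N^{-2}\,\mathbb E[\psi(o)J]\lesssim N^{-2}\sqrt{A\,\mathbb EJ^2},\tag{21}$$

where

$$J=\sum_{u,v\in K_o}d_\eta(u,v)\,\mathbf 1\{o\text{ lies on a shortest open path from }u\text{ to }v\}.$$

**Step 5: $\mathbb EJ^2\lesssim\chi^8$.** Consider a quadruple $(u,v,u',v')$ contributing to $J^2$. Take a shortest open path from $u$ to $v$ through $o$. Attach $u'$, and then $v'$, by simple open paths stopped on first hitting what has already been built. The result is an open tree $\mathcal T$. The weight $d_\eta(u,v)\,d_\eta(u',v')$ is at most the number of pairs $(w,w')$ of vertices of $\mathcal T$.

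For each such pair, cut $\mathcal T$ at $o$, at the two attachment points, and at $w$ and $w'$. This produces eight edge-disjoint open paths, some possibly of length zero. They join nine labelled vertices according to one of boundedly many abstract trees. The nine vertices are $o,u,v,u',v',w,w'$ and the two attachment points.

For a given abstract tree and given positions of its vertices, the BK inequality bounds the probability by a product of eight factors $\tau$. Summing over the eight vertices other than $o$, leaves first, gives $\chi^8$. Hence $\mathbb EJ^2\lesssim\chi^8$.

Now (21) gives $\Lambda\lesssim\sqrt A$. With (19) and (20),

$$\chi^{-3/2}\lesssim\chi^{-2}\sqrt D+\sqrt A .$$

Multiplying by $\chi^2$ and squaring proves the first assertion. So every field has $D\gtrsim\chi$ or $A\gtrsim\chi^{-3}$, and Proposition 4 gives the second. ∎

## 6. Proof of Theorem 1

Choose $\varepsilon_0\le\min(p_c/2,1/8)$ with $\chi(p_c-\varepsilon_0)\ge\chi_0$. Put

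$$\varepsilon=\max\{|p-p_c|,\ \varepsilon_0\mu^{1/4}\}\le\varepsilon_0 .$$

Then $\varepsilon\asymp|p-p_c|+\mu^{1/4}$ and $\mu/\varepsilon\lesssim\varepsilon^3$.

**Lower bound in (1).** By Theorem 2, Proposition 9 and (P1),

$$\kappa(p,\mu)\ge\kappa(p_c-\varepsilon,\mu)\gtrsim\min\{\mu/\varepsilon,\varepsilon^3\}\gtrsim\mu/\varepsilon .$$

**Upper bound in (1).** If $p=p_c-\varepsilon$, use the first bound of Proposition 6. Otherwise, either $\varepsilon=p-p_c$, or $\varepsilon=\varepsilon_0\mu^{1/4}$ and so $\varepsilon^3\le\mu/\varepsilon$. In both cases the claim follows from

$$\kappa(p,\mu)\le\kappa(p_c+\varepsilon,\mu)\lesssim\varepsilon^3+\mu/\varepsilon.$$

Taking $p=p_c$ in (1) gives $\kappa(p_c,\mu)\asymp\mu^{3/4}$.

**Sharpness above $p_c$ on the tree.** It suffices to show that $A(f)\gtrsim(p-p_c)^3$ for every field $f$. We use the standard Galton–Watson flow.

For $e=(o,s)$, let $f_e(x)$ be the $e$-coordinate of $f(x,\eta)$, and put

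$$\mathcal E_e=\sum_{\{x,y\}\text{ open}}(f_e(y)-f_e(x))^2 .$$

Expand the norm in $A$ into coordinates, and exchange the roles of the two edges by mass transport. This gives $A(f)=\Delta^{-1}\sum_s\mathbb E\,\mathcal E_{(o,s)}$.

The coordinate $b_e$ is the indicator of the side of $e$ containing $s$. Moreover,

$$\sum_x\mathbb E(f_e(x)-b_e(x))^2\le2\,\mathbb E\|f(o,\eta)\|^2.$$

So $f_e-b_e\in\ell^2$ almost surely.

Let $m=(d-1)p>1$. For each vertex $x$, let $W_x$ be the martingale limit of the branching process of its open descendants, directed away from $e$. Then $\mathbb EW_x=1$ and $\mathbb EW_x^2\lesssim(m-1)^{-1}$. Also $W_x=m^{-1}\sum_yW_y$, where the sum is over the open children of $x$.

Define a flow $\theta$ on open edges as follows.

* Put $\theta(e)=\eta_eW_oW_s$.
* Send $\eta_eW_o\,m^{-k}W_x$ into each generation-$k$ open descendant $x$ of $s$, from its parent.
* On the side of $o$, use the symmetric rule, with the flow directed towards $o$.

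This flow is divergence-free. By independence,

$$\mathbb E\|\theta\|^2=p\,(\mathbb EW_o^2)^2\Big(1+2\sum_{k\ge1}m^{-k}\Big)\lesssim(p-p_c)^{-3}.$$

A square-summable divergence-free flow is orthogonal to the gradient of every $\ell^2$ function. So pairing $\theta$ with the gradient of $f_e$ gives the same result as pairing it with the gradient of $b_e$, namely $\theta(e)$. By Cauchy–Schwarz,

$$p^2=(\mathbb E\,\theta(e))^2\le\mathbb E\|\theta\|^2\;\mathbb E\,\mathcal E_e .$$

Hence $A(f)\gtrsim(p-p_c)^3$. ∎

**Scope.** The theorem does not cover $\mathbb Z^d$ with $d\le10$, or the nonamenable graphs in [G1] other than trees. On $\mathbb Z^d$ with $p-p_c\gg\mu^{1/4}$, we have not proved a lower bound matching (1). By Proposition 4, $\kappa\ge\inf_fA(f)$, which is the static effective conductivity up to normalization. A static lower bound of order $(p-p_c)^3$ would therefore suffice there. The static, slightly supercritical problem is the subject of the recent preprint [S]. We do not use that work, and we claim nothing new about the static model.
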